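# A proof of Geelen's Growth Rate Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\tau_a(M)$ be the least number of sets of rank at most $a$ that cover a matroid $M$. We prove that, in a minor-closed class omitting some rank-$(a+1)$ uniform matroid, $\tau_a$ grows at most linearly, quadratically, or exponentially with the rank. In the quadratic case the class contains all graphic matroids or all bicircular matroids. This was conjectured by Geelen in 2008. The exponential case is due to Geelen and Nelson and to Nelson; we prove the linear and quadratic cases.

## 1. Introduction

Matroids are finite, and all bounds in this section refer to matroids of positive rank. We prove the following conjecture of Geelen [1], in the form stated in [6, Conjecture 1.2].

**Theorem 1.** *Let $a\ge1$ and let $\mathcal M$ be a minor-closed class of matroids. There is a constant $c$ such that one of the following holds.*

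1. *$\tau_a(M)\le c\,r(M)$ for all $M\in\mathcal M$.*
2. *$\tau_a(M)\le c\,r(M)^2$ for all $M\in\mathcal M$, and $\mathcal M$ contains all graphic matroids or all bicircular matroids.*
3. *For some prime power $q$, $\tau_a(M)\le c\,q^{r(M)}$ for all $M\in\mathcal M$, and $\mathcal M$ contains all $\mathrm{GF}(q)$-representable matroids.*
4. *$\mathcal M$ contains all rank-$(a+1)$ uniform matroids.*

**Previous results.** For $a=1$ this is the Growth Rate Theorem of Geelen, Kabell, Kung and Whittle [2, 4, 5]. For general $a$, Geelen and Nelson [6] proved a version in which outcomes 1 and 2 are replaced by a bound $r(M)^c$, and outcome 3 has the bound $r(M)^cq^{r(M)}$. Nelson [10] improved the latter to $cq^{r(M)}$. To my knowledge this was the best result for $a\ge2$. In the polynomial case it gives only an exponent depending on the class.

**What is new.** We show that the exponent is always $1$ or $2$, and determine which. A matroid is *round* if it is not the union of two proper flats, or equivalently if it has no two disjoint cocircuits. We write $B(K_n)$ for the bicircular matroid of $K_n$.

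**Theorem 2.** *For every $h\ge2$ there is $c$ such that every matroid $M$ with no round minor of rank $h$ has at most $c\,r(M)$ maximal round flats. Consequently, for all $1\le a<b$ and $n$, there is $c'$ such that $\tau_a(M)\le c'r(M)$ whenever $M$ has no $U_{a+1,b}$-, $M(K_n)$- or $B(K_n)$-minor.*

**Theorem 3.** *For all $1\le a<b$ and $n$, there is $c$ such that $\tau_a(M)\le c\,r(M)^2$ whenever $M$ has no $U_{a+1,b}$-minor and no $\mathrm{PG}(n-1,q)$-minor for any prime power $q$.*

Both orders of growth are best possible. Indeed $\tau_a(M)\ge r(M)/a$ always, and both $M(K_n)$ and $B(K_n)$ have $\tau_a=\Omega_a(n^2)$.

Section 3 develops ideas on thickness and weighted covers from [6]. Section 4 proves Theorem 2; the plan of passing through a round minor comes from Geelen and Whittle [5]. Sections 5–7 prove Theorem 3. We first show that a certain bounded configuration contradicts the polynomial bound of [6]. We then find that configuration in any matroid of superquadratic density, using an expander obtained in the spirit of Komlós and Szemerédi [7].

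## 2. Conventions and quoted results

We follow Oxley [11], except that **contracted elements are kept as loops**. Thus $M/C$ has ground set $E(M)$ and rank function
$$r_M(X\mid C)=r_M(X\cup C)-r_M(C),$$
and its flats are the flats of $M$ containing $C$. Loops affect none of our hypotheses.

We write $X+x$ for $X\cup\{x\}$, and $\sqcap(X,Y)=r(X)+r(Y)-r(X\cup Y)$. A set *spans* everything in its closure. We often use the fact that if $I$ is independent in $M/X$, then contracting $I$ does not change the restriction to $\operatorname{cl}_M(X)$.

We use the following published results.

**(A)** (Geelen–Kabell [3]; see [6, Theorem 2.1].) If $1\le a<b$, and $M$ has rank greater than $a$ and no $U_{a+1,b}$-minor, then $\tau_a(M)\le\binom{b-1}{a}^{r(M)-a}$.

**(B)** (Geelen–Kabell [3].) For all $k,n$, every matroid of sufficiently large rank has $k$ disjoint cocircuits or a $U_{n,2n}$-, $M(K_n)$- or $B(K_n)$-minor.

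**(C)** (Geelen–Nelson [6, Theorem 1.3 with $q=1$].) Under the hypotheses of Theorem 3, $\tau_a(M)\le (r(M)+1)^{c_0}$ for some positive integer $c_0=c_0(a,b,n)$.

**(D)** (Nelson [10, Theorem 1.1].) A minor-closed class satisfies outcome 3 or 4 of Theorem 1, or there is $c$ such that $\tau_a(M)\le r(M)^c$ for all its members of rank at least $2$.

**(E)** (Tutte's Linking Theorem; see [11, Section 8.5].) For disjoint $A_1,A_2\subseteq E(M)$, the maximum of $\sqcap_{M/C}(A_1,A_2)$ over $C\subseteq E(M)\setminus(A_1\cup A_2)$ equals the minimum of $\sqcap_M(X_1,X_2)$ over partitions $(X_1,X_2)$ of $E(M)$ with $A_i\subseteq X_i$.

**(F)** (Kővári–Sós–Turán [8].) For fixed $\ell$, a bipartite graph with $m$ vertices on each side and no $K_{\ell,\ell}$-subgraph has $o(m^2)$ edges.

## 3. Solid sets

Fix an integer $d\ge2$. A set $X\subseteq E(M)$ is *$d$-solid*, or just *solid*, if whenever $X$ is contained in a union of $d$ flats (not necessarily distinct), it is contained in one of them. Equivalently, $X$ is not a union of $d$ sets of smaller rank. This is $(d+1)$-thickness in [6]. The $2$-solid sets are the round sets, and every solid set is round.

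The following facts are immediate.

- Solidity of $X$ depends only on $M|X$. Sets of rank at most $1$, including $\varnothing$, are solid.
- The closure of a solid set is solid, and a solid set of $M$ is solid in every $M/C$.
- If $X$ is solid and $F$ is a flat not containing $X$, then $X\setminus F$ spans $X$.

A *block* is a maximal solid set. Blocks are flats, and they cover $E(M)$.

**Lemma 3.1.** *The blocks $F$ spanned by a set $X$ satisfy $\sum_F d^{r(F)}\le d^{r(X)}$.*

*Proof.* We may assume that $X$ is a flat, and we use induction on its rank. If $X$ is solid, it contains no block other than possibly itself. Otherwise $X$ is a union of $d$ flats of smaller rank, and each block in $X$ lies in one of them. ∎

A sequence $z_1,\dots,z_m$ is *$d$-fresh* if no $z_i$ is spanned by a $d$-solid subset of $\{z_1,\dots,z_{i-1}\}$. Subsequences of fresh sequences are fresh.

**Lemma 3.2.** *A $d$-fresh sequence of rank $\rho$ has fewer than $d^\rho$ terms.*

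*Proof.* If $\rho=0$, the sequence is empty. Otherwise $\{z_1,\dots,z_{m-1}\}$ either has rank less than $\rho$ or is not solid. In both cases it is a union of $d$ sets of rank less than $\rho$. By induction, $m\le d(d^{\rho-1}-1)+1<d^\rho$. ∎

Give a block $F$ the *weight* $d^{2r(F)}$. For $k\ge1$, let $w_k(M)$ be the total weight of the blocks of rank at least $k$.

Suppose that $M$ is a restriction of $N$ and $e$ is a nonloop of $N$. We say that $e$ *affects* a block $F$ of $M$ if either $e\in\operatorname{cl}_N(F)$, or
$$F\subseteq\operatorname{cl}_N(L+e)\quad\text{for some block $L\ne F$ of $M$ with }r(L)\ge r(F).$$

**Lemma 3.3.** *Let $M'=(N/e)|E(M)$. The blocks of $M$ of rank at least $k$ affected by $e$ have total weight at least $w_k(M)-w_k(M')$.*

*Proof.* Each unaffected block of rank at least $k$ is solid and has the same rank in $M'$. Assign it to a block of $M'$ containing it. It suffices to show that a block $G$ of $M'$, with $r_{M'}(G)=\rho$, receives total weight at most $d^{2\rho}$.

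If some assigned block $L$ has rank $\rho$, then $G\subseteq\operatorname{cl}_N(L+e)$, so no other block is assigned to $G$. Otherwise all assigned blocks have rank at most $\rho-1$. Since $r_M(G)\le\rho+1$, Lemma 3.1 bounds their total weight by $d^{\rho-1}d^{\rho+1}$. ∎

## 4. The linear bound

In this section $d=2$, the integer $h\ge2$ is fixed, and **no matroid considered has a round minor of rank $h$**. Since contraction preserves roundness, all blocks have rank less than $h$.

A *star system over* $W\subseteq E(M)$ is a family $X_1,\dots,X_m$ of sets of nonloops of $M/W$ such that
$$r(X_j\mid W)=1\ \text{ for all }j,\qquad r(X_1\cup\dots\cup X_m\mid W)=m.$$

**Lemma 4.1.** *If a star system over $W$ has $r_M(X_j)>h$ for all $j$, then $m\le2^h r_M(W)$.*

*Proof.* We use induction on $r_M(W)$. We may assume that $m\ge1$, so that $r_M(W)\ge h$, and that each $X_j$ is independent of size $h+1$.

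We choose distinct $x_j,z_j\in X_j$ for $j=1,\dots,m$ in turn. Put $N=M/\{x_1,\dots,x_{j-1}\}$ and $U=\operatorname{cl}_N(W)$. Then $z_1,\dots,z_{j-1}\in U$. The set $X_j$ is independent in $N$ and disjoint from $U$, and $r_N(X_j\mid U)=1$.

Let $Z$ be a basis of $U$ in $N/X_j$. In $N'=N/Z$, the set $X_j$ is independent and spans $U$, and $U$ has rank $h$. So $U=H_1\cup H_2$ for flats $H_i$ of $N'$ of rank less than $h$. For each $i$, the parallel classes of $N'/H_i$ partition $X_j$ into at least two parts. Any two such partitions separate a common pair; take this pair as $x_j,z_j$.

Every round subset $T$ of $N|U$ lies in $H_1$ or $H_2$, so $z_j\notin\operatorname{cl}_N(T+x_j)$. Contracting $x_j$ does not change $N|U$. It follows that $z_1,\dots,z_m$ is $2$-fresh in $M_1=M/\{x_1,\dots,x_m\}$.

Each flat $\operatorname{cl}_{M_1}(X_l)$ has rank at most $h$, so it contains fewer than $2^h$ of the $z_j$ by Lemma 3.2. Hence some $z_j$ lies in $\operatorname{cl}_{M_1}(X_l)$ for fewer than $2^h$ indices $l$, one of which is $j$.

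For every other $l$, we have $x_j\notin\operatorname{cl}_M(X_l)$ and $z_j\notin\operatorname{cl}_M(X_l+x_j)$. These sets $X_l$ are therefore independent in $M/\{x_j,z_j\}$, where they form a star system over $W$. In that matroid $W$ has rank $r_M(W)-1$. By induction, $m-2^h\le2^h(r_M(W)-1)$. ∎

The next lemma uses a sampling idea familiar from graph theory; compare [9].

**Lemma 4.2.** *Let $K\ge4h$ be an integer. If a star system over $W$ has $r_M(X_j)>K$ for all $j$, then $m\le2^{h+3}h\,r_M(W)/K$.*

*Proof.* Let $B$ be a basis of $W$. For each $j$ there is a $K$-set $D_j\subseteq B$ such that $X_j\cup(B\setminus D_j)$ spans $W$. Form $J\subseteq B$ by including each element independently with probability $4h/K$.

In $M/(B\setminus J)$ the sets $X_j$ still form a star system over $W$. There $W$ has rank $|J|$, and $X_j$ has rank at least $1+|J\cap D_j|$. The variable $|J\cap D_j|$ has mean $4h$ and variance at most $4h$. By Chebyshev's inequality it is at least $h$ with probability at least $1/2$. Lemma 4.1 now gives $m/2\le2^h\,\mathbb E|J|$. ∎

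**Lemma 4.3.** *For all positive integers $\ell,\lambda$ and all $0<\varepsilon\le1$, there is a constant $c$ with the following property. Let $M$ have rank $r\ge1$, let $X\subseteq E(M)$ with $|X|\le\lambda r$, and let $\mathcal F$ be a set of blocks. Suppose that*

- *each $F\in\mathcal F$ is spanned by a set $A_F\subseteq X$ of size at most $\ell$, and*
- *each set of rank at most $\varepsilon r$ spans at most half of the members of $\mathcal F$.*

*Then $|\mathcal F|\le cr$.*

*Proof.* Let $n=|\mathcal F|$. Call an element of $X$ *heavy* if it lies in more than $2\ell n/(\varepsilon r)$ of the sets $A_F$, and *light* otherwise. There are at most $\varepsilon r/2$ heavy elements.

Put $p=\varepsilon/(8\lambda(\ell+1))$. Label the light elements independently, using each of the labels $1,\dots,\ell+1$ with probability $p$, and the label $\infty$ otherwise. Let $R_i$ consist of the heavy elements and the elements with label at most $i$. By Markov's inequality, $|R_{\ell+1}|\le\varepsilon r$ with probability at least $3/4$. Hence
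$$\sum_{F\in\mathcal F}\Pr\big(F\not\subseteq\operatorname{cl}(R_{\ell+1})\big)\ge 3n/8.\tag{1}$$

For $1\le i\le\ell$, call $F$ *$i$-critical* if some $u\in A_F$ with label $i+1$ satisfies
$$F\subseteq\operatorname{cl}(R_i+u),\qquad F\not\subseteq\operatorname{cl}(R_{i+1}-u).\tag{2}$$

Fix $F$, and let $u_1,\dots,u_l$ be the light elements of $A_F$. Condition on all other labels, and put $R_i'=R_i\setminus\{u_1,\dots,u_l\}$. Suppose that $R'_{\ell+1}$ does not span $F$. Define
$$S_j=R'_{\ell+1-j}\cup\{u_1,\dots,u_j\}\qquad(0\le j\le l).$$
Then $S_l$ spans $F$ and $S_0$ does not. Let $j$ be least such that $S_j$ spans $F$, and put $i=\ell+1-j$. With probability at least $p^\ell$, the elements $u_1,\dots,u_{j-1}$ get label $1$, the element $u_j$ gets label $i+1$, and $u_{j+1},\dots,u_l$ get label $\infty$. In that case $R_i+u_j=S_j$ and $R_{i+1}-u_j=S_{j-1}$, so $F$ is $i$-critical.

By (1), we can therefore fix a labelling and an $i$ with at least $\gamma n$ $i$-critical blocks, where $\gamma=3p^\ell/(8\ell)$. Assign each such block to a light element $u\in A_F$ witnessing (2). Each element $u$ used satisfies $u\notin\operatorname{cl}(R_{i+1}-u)$, so the elements used are independent in $M/R_i$. Thus the sets
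$$X_u=\operatorname{cl}(R_i+u)\setminus\operatorname{cl}(R_i)$$
form a star system over $R_i$, with at most $r$ members.

If $F$ is assigned to $u$, then $F\setminus\operatorname{cl}(R_i)$ spans $F$, so $X_u$ spans $F$. By Lemma 3.1, if more than $2^K$ blocks are assigned to $u$, then $r(X_u)>K$. Each $u$ is light, so Lemma 4.2 gives, for every $K\ge4h$,
$$\gamma n\le2^Kr+\frac{2^{h+3}hr}{K}\cdot\frac{2\ell n}{\varepsilon r}.$$
Choose $K$, depending only on $h,\ell,\lambda,\varepsilon$, so that the last term is at most $\gamma n/2$. Then $n\le2^{K+1}r/\gamma$. ∎

**Proof of Theorem 2.** We find constants $c_k$ with $w_k(M)\le c_kr(M)$, by downward induction on $k$. We may take $c_h=0$. Let $1\le k<h$, and suppose that an integer $c_{k+1}$ has been found.

Among the positive-rank minors of a given matroid, choose $M$ maximizing $\alpha=w_k(M)/r(M)$, and put $r=r(M)$. We must bound $\alpha$, and may assume $\alpha>0$. Let $\mathcal F$ be the set of blocks of rank at least $k$. For each nonloop $e$ we have $w_k(M/e)\le\alpha(r-1)$. By Lemma 3.3,
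$$\text{each nonloop affects members of $\mathcal F$ of total weight at least }\alpha.\tag{3}$$

Let $X_0$ be the union of one basis from each block of rank greater than $k$. Then $|X_0|\le c_{k+1}r$. Take a maximal sequence $e_1,\dots,e_m$ such that no $e_i$ is spanned by $2h$ or fewer elements of $X_0\cup\{e_1,\dots,e_{i-1}\}$.

We claim that each $F\in\mathcal F$ is affected by at most $h$ of the $e_i$. Any $h$ of the $e_i$ are independent, so $F$ contains at most $h-1$ of them.

Suppose that $e_i\notin F$ affects $F$, through a block $L_i$. Since $F\not\subseteq L_i$, we have $e_i\notin L_i$ and $e_i\in\operatorname{cl}(L_i\cup F)$. If $r(L_i)=r(F)$, then any two of $F$, $L_i$, $\{e_i\}$ span the third. Their union is then round, contrary to the maximality of $F$. So $r(L_i)>k$, and $X_0$ contains a basis of $L_i$. If this happens for two indices $i<j$, then
$$e_j\in\operatorname{cl}(L_j\cup F)\subseteq\operatorname{cl}(L_j\cup L_i+e_i),$$
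contrary to the choice of $e_j$. This proves the claim.

By (3) and the claim, $m\alpha\le h\,w_k(M)$, so $m\le hr$. Thus $X=X_0\cup\{e_1,\dots,e_m\}$ has size at most $(c_{k+1}+h)r$. By maximality of the sequence, every element is spanned by at most $2h$ elements of $X$. So every block is spanned by at most $2h^2$ elements of $X$.

We have $|\mathcal F|\ge4^{-h}\alpha r$, whereas a flat $S$ contains at most $w_k(M|S)\le\alpha\,r(S)$ members of $\mathcal F$. So Lemma 4.3 applies with $\ell=2h^2$, $\lambda=c_{k+1}+h$ and $\varepsilon=4^{-h}/2$. It bounds $|\mathcal F|/r$, and hence $\alpha$, by a constant. This completes the induction, and the case $k=1$ is the first assertion of the theorem.

For the second assertion, note that $U_{n',2n'}$ has a $U_{a+1,b}$-minor when $n'\ge b$. By (B), there is $h=h(a,b,n)$ such that the matroids in question have no round minor of rank $h$. By (A), each block is covered by a bounded number of sets of rank at most $a$. ∎

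## 5. Generic points

In Sections 5–7 we fix $a,b,n$ as in Theorem 3, and let $\mathcal C$ be the class of matroids satisfying its hypotheses. We may assume $n\ge a+2$. For $q\ge b$, the geometry $\mathrm{PG}(n-1,q)$ has a $U_{a+1,b}$-restriction, given by a Vandermonde matrix. So $\mathcal C$ is defined by excluding the finite list consisting of $U_{a+1,b}$ and the $\mathrm{PG}(n-1,q)$ with $q<b$. All these matroids are simple.

From now on, fix $d$ with $d\ge2^{|E(N)|}$ for every $N$ on this list. Then **solid sets in members of $\mathcal C$ have rank at most $a$**. Otherwise we could contract to a solid matroid of rank $a+1$, contradicting (A).

For a nonempty set $L\subseteq E(M)$, *adding a generic point $g$ to $L$* means taking the principal extension on $\operatorname{cl}(L)$ [11, Section 7.2]. Thus, for $Y\subseteq E(M)$, we have $g\in\operatorname{cl}(Y)$ if and only if $L\subseteq\operatorname{cl}(Y)$.

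**Lemma 5.1.** *The class $\mathcal C$ is closed under adding a generic point to a nonempty solid set.*

*Proof.* Let $M'$ be obtained from $M\in\mathcal C$ by adding $g$ to $L$, and suppose that $(M'/C)|S$ is on the excluded list. Consider the flats $\operatorname{cl}_M((C-g)\cup A)$ with $A\subseteq S-g$. There are at most $d$ of them, so some $f\in L$ avoids all those that do not contain $L$. Then
$$r\big((C-g)\cup A+f\big)=r\big((C-g)\cup A+g\big)\qquad\text{for all }A\subseteq S-g.$$
If $g\in S$, then $f\notin S$, because the minor is simple. So replacing $g$ by $f$, wherever it occurs in $C$ or $S$, gives an isomorphic minor of $M$. This is a contradiction. ∎

Put $\mu=a+d^a$ and $P(x)=\mu(x+1)^{c_0}$, with $c_0$ from (C). Call a set *scattered* if each of its subsets of rank at most $a$ has at most $\mu$ elements. By (C), in any member of $\mathcal C$,
$$\text{a scattered set has at most $P(r(Z))$ elements in }\operatorname{cl}(Z).\tag{4}$$

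For $M\in\mathcal C$ of positive rank, let $M^+\in\mathcal C$ be obtained by successively adding a generic point $g_F$ to each block $F$ of $M$.

**Lemma 5.2.** *The set of points $g_F$ is scattered in $M^+$. In particular, $M$ has at most $P(r(M))$ blocks.*

*Proof.* Let $Y$ be a set of these points with rank at most $a$. At most $a$ members of $Y$ are not spanned by earlier members of $Y$. Every other $g_F\in Y$ has $F\subseteq\operatorname{cl}(Y)$, and there are at most $d^a$ such blocks by Lemma 3.1. The second assertion follows from (4). ∎

Two elements $x,y$ are *tied* if $\operatorname{cl}(L+x)=\operatorname{cl}(L+y)$ for some solid set $L$. Tied elements remain tied, by the same $L$, in extensions and contractions.

## 6. A forbidden configuration

Fix an integer $t\ge2$ such that, with $k=5t^3$,
$$2^{(t-1)/2}>(2t)^aP(k).\tag{5}$$

An *$s$-system* is a family of $ks$ mutually skew triangles, coloured with $k$ colours, with $s$ triangles of each colour. A circuit is *colourful* if it meets triangles of at least $t$ colours.

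We will use the following observation.

**(O)** If $S$ is the union of a system and $\sqcap(Z,S)\le\ell$, then all but at most $\ell$ of its triangles are mutually skew triangles after $Z$ is contracted.

To see this, order the triangles and discard each one that has rank less than $2$ over the union of $Z$ and its predecessors.

**Lemma 6.1.** *For every $\ell$ there is $s_1$ with the following property. If $Q$ is spanned by an $s_1$-system, and $E(Q)$ is not a union of two sets of rank less than $r(Q)-\ell$, then $Q$ has a colourful circuit.*

*Proof.* For a triangle $T$ of the system, let $Q_T$ be the rank-$2$ matroid obtained by contracting all the other triangles. Say that $x$ *touches* $T$ if $x$ is a nonloop of $Q_T$.

Take a basis of $Q$ with two elements from each triangle. If an element touches triangles of $t$ colours, then its fundamental circuit is colourful. So assume that no element does.

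For each ordered pair $(T,T')$ of triangles, let $\Lambda(T,T')$ be a basis, in $Q_T$, of the set of elements touching $T'$. It has at most two elements, and they touch both $T$ and $T'$.

Suppose that a proper flat $H_T$ of $Q_T$ is given for every $T$. Call $(T,T')$ *blocked* if $\Lambda(T,T')\subseteq H_T$. We claim that there are no families $\mathcal A,\mathcal A'$, each of $\ell+1$ triangles, with every pair in $\mathcal A\times\mathcal A'$ blocked.

If there were, then $E(Q)$ would be the union of $\bigcap_{T\in\mathcal A}H_T$ and the set of elements touching no member of $\mathcal A'$. The second set has rank $r(Q)-2(\ell+1)$. The first has rank at most $r(Q)-\ell-1$, because each $H_T$ is a flat of $Q$ that contains every triangle except $T$. This contradicts the hypothesis. So by (F), if $s_1$ is large, then for every choice of the flats $H_T$ the proportion of blocked pairs is at most $1/(5t)$.

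Choose triangles $T_1,\dots,T_t$ independently and uniformly at random, and consider three bad events.

- Two of the $T_i$ have the same colour. This has probability at most $\binom t2/k\le1/10$.
- An element of some $\Lambda(T_i,T_{i+1})$ touches some $T_j$ with $j\notin\{i,i+1\}$. This has probability at most $2t^3/k=2/5$.
- Either $\Lambda(T_1,T_2)=\varnothing$, or $\Lambda(T_i,T_{i+1})\subseteq\operatorname{cl}_{Q_{T_i}}(x)$ for some $1<i<t$ and some $x\in\Lambda(T_{i-1},T_i)$.

For the first part of the last event, take $H_T=\operatorname{cl}_{Q_T}(\varnothing)$. For the second, condition on $T_{i-1}$, and let $H_T$ be the closure in $Q_T$ of the first, or respectively the second, element of $\Lambda(T_{i-1},T)$. If that element does not exist, use $\varnothing$. This shows that the last event has probability at most $2t/(5t)=2/5$.

Fix a choice avoiding all three events. We can then successively pick $x_i\in\Lambda(T_i,T_{i+1})$ for $1\le i<t$, with $x_{i-1}$ and $x_i$ nonparallel in $Q_{T_i}$ when $i>1$. For each $i$, add one or two elements of $T_i$ to those of $x_{i-1},x_i$ that exist, so as to obtain a triangle $\Delta_i$ of $Q_{T_i}$.

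Let $Q'$ be obtained from $Q$ by contracting all triangles other than $T_1,\dots,T_t$. It has rank $2t$, and $C=\bigcup_i\Delta_i$ has $2t+1$ elements. So $C$ contains a circuit $C'$ of $Q'$. In the contraction $Q_{T_i}$, the set $C'$ is a union of circuits, and the nonloops of $C$ are exactly the elements of $\Delta_i$. Hence $C'$ contains all or none of $\Delta_i$. Consecutive $\Delta_i$ intersect, so $C'=C$. A circuit of $Q$ containing $C$ is colourful. ∎

**Lemma 6.2.** *For every $s'$ there is $s$ with the following property. If $Q\in\mathcal C$ is round and has an $s$-system, then it has a colourful circuit $C$ such that some of the triangles form an $s'$-system in $Q/C$.*

*Proof.* Put $\ell=2kb$, take $s_1$ from Lemma 6.1, and let $s$ be large. Choose an $s_1$-subsystem $\mathcal T$. Divide the other triangles into $s-s_1$ *groups*, each having one triangle of each colour. Let $B$ be a basis of $Q$ containing two elements of every triangle, and let $B_1$ consist of its elements in triangles of $\mathcal T$.

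The matroid $Q_1=Q/(B\setminus B_1)$ is round and has rank $2ks_1$. Let $A$ consist of the terms of a maximal $2$-fresh sequence in $Q_1$, together with the triangles of $\mathcal T$. By Lemma 3.2, $|A|$ is bounded independently of $s$. Every element of $Q_1$ is spanned by a round subset of $A$, so any two flats covering $A$ cover $Q_1$. Consequently,
$$\text{if }A=A'\cup A'',\text{ then $A'$ or $A''$ spans }Q_1.\tag{6}$$

The dual matroid $R=((Q/A)|B)^*$ has rank function
$$r_R(Y)=r_Q(A\mid B\setminus Y).$$
In particular $r(R)\le|A|$. It has no $U_{b,2b}$-minor, since $U_{b,2b}$ is self-dual and is not in $\mathcal C$. By (A), $R$ is covered by sets of rank less than $b$ whose number is bounded independently of $s$.

The $2k$ basis elements of a group lie in at most $2k$ of these sets. For large $s$, some $s'+\ell$ groups use the same sets. If $B_2$ is the set of basis elements in these groups, then
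$$r_Q(A\mid B\setminus B_2)=r_R(B_2)\le\ell.\tag{7}$$

Let $Q_2=Q/(B\setminus(B_1\cup B_2))$, let $A_0$ be a basis of $A$ in $Q_2/B_1$, and put $Q_3=(Q_2/A_0)|A$. Then $|A_0|\le\ell$ by (7), and $\mathcal T$ is a spanning $s_1$-system of $Q_3$. A subset of $A$ that spans $Q_1$ has rank at least $|B_1|$ in $Q_2$, and hence rank at least $r(Q_3)-\ell$ in $Q_3$. By (6) and Lemma 6.1, $Q_3$ has a colourful circuit.

This extends to a colourful circuit $C$ of $Q$ contained in $A\cup(B\setminus B_2)$. By (7), $\sqcap_Q(C,B_2)\le\ell$. Now apply (O) to the $s'+\ell$ chosen groups. ∎

**Lemma 6.3.** *Let $M\in\mathcal C$, let $W$ be an independent $k$-set, and put $U=\operatorname{cl}_M(W)$. Suppose that a circuit $C$ of $M/W$ contains distinct elements $x_1,\dots,x_t$ that are tied in $M$ to distinct elements $e_1,\dots,e_t$ of $W$, respectively. Then there is a matroid $M'\in\mathcal C$, obtained from $M$ by contractions and extensions, such that*

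1. *$M'|U=M|U$;*
2. *some $z\in\operatorname{cl}_{M'}(W)$ is spanned in $M'$ by no solid subset of $U$;*
3. *$M/(W\cup C\cup I)$ is a spanning restriction of $M'/W$, for some $I\subseteq E(M)$ with $|I|\le at$.*

*Proof.* Let the solid set $L_i$ tie $x_i$ to $e_i$. Let $I$ be a basis of $L_1\cup\dots\cup L_t$ in $M/(W\cup C)$, so $|I|\le at$. Form $N\in\mathcal C$ from $M/I$ by successively adding generic points $y_1,\dots,y_t$ to $L_1,\dots,L_t$. In $N/W$, the set $C$ is a circuit spanning every $L_i$, and $L_i$ spans $x_i$.

For $\sigma\subseteq\{1,\dots,t\}$, obtain $C_\sigma$ from $C$ by replacing $x_i$ with $y_i$ for each $i\in\sigma$. We claim that every $C_\sigma$ is a circuit of $N/W$ with the same closure as $C$.

Suppose this holds for some $\sigma\subseteq\{1,\dots,i-1\}$, and work in $N/W$. The independent set $C_\sigma-x_i$ spans $y_i$. None of its proper subsets spans $x_i$, so none spans $L_i$, and so none spans $y_i$. Thus $C_\sigma-x_i+y_i$ is a circuit with the same closure. The claim follows by induction.

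Let $J$ be the set of $i$ with $y_i\notin\operatorname{cl}_N(C\cup\{y_1,\dots,y_{i-1}\})$, and put $Y=C\cup\{y_i:i\in J\}$. Then $Y$ has nullity at most $1$ in $N$. For $i\notin J$, the set $Y$ spans $L_i$, and hence spans $e_i$. Therefore
$$t-|J|\le\sqcap_N(Y,W)=r_N(Y)-(|C|-1)\le|J|+1,$$
so $|J|\ge(t-1)/2$.

Let $F$ be a block of $M|U$. The matroid $(N/F)|Y$ has nullity at most $a+1$. If $\sigma\subseteq J$ and $C_\sigma$ is dependent in this matroid, then it is a circuit, because its proper subsets are independent in $N/U$. Then $Y\setminus C_\sigma$ is a hyperplane of the dual. All such hyperplanes have the same rank, at most $a$, and have bases among the at most $2t$ elements $x_i,y_i$. So $C_\sigma$ is dependent in $N/F$ for at most $(2t)^a$ sets $\sigma\subseteq J$.

By Lemma 5.2, $M|U$ has at most $P(k)$ blocks. By (5), some $\sigma\subseteq J$ makes $C_\sigma$ independent in $N/F$ for every block $F$ of $M|U$. Choose $z\in C_\sigma$ and let $M'=N/(C_\sigma-z)$.

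The set $I\cup(C_\sigma-z)$ that we contracted is independent over $W$, which gives 1. In $M'$, the element $z$ is spanned by $W$ but by no block of $M|U$, which gives 2. Finally, $C_\sigma-z$ and $C$ have the same closure in $N/W$, which gives 3. ∎

An *$s$-configuration* is a pair $(M,W)$, where $M\in\mathcal C$ and $W$ is an independent $k$-set, such that

- $M/W$ is round, and
- $M/W$ has an $s$-system, coloured by the elements of $W$, in which every element of a triangle of colour $e$ is tied to $e$ in $M$.

**Proposition 6.4.** *For some $s$ there is no $s$-configuration.*

*Proof.* Given $s'$, let $s$ be supplied by Lemma 6.2 for $s'+at$, and let $(M,W)$ be an $s$-configuration. Apply Lemma 6.2 to $M/W$, and then apply Lemma 6.3 to the resulting circuit.

The matroid $M'/W$ is round, because it has a round spanning restriction. By (O), some of the original triangles form an $s'$-system in it, and ties are preserved. So $(M',W)$ is an $s'$-configuration. The restriction to $\operatorname{cl}_M(W)$ is unchanged, and $\operatorname{cl}_{M'}(W)$ has an element spanned by no solid subset of $\operatorname{cl}_M(W)$.

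If the initial $s$ is large enough, we can perform this step $d^k$ times. The new elements form a $d$-fresh sequence of length $d^k$ and rank at most $k$. This contradicts Lemma 3.2. ∎

## 7. The quadratic bound

We now prove Theorem 3. Take $s$ from Proposition 6.4, and put
$$\nu=2(\mu+1),\qquad\theta=ks\nu,\qquad\rho=k+(k\nu+1)\theta,$$
$$D=P(k)+2P(\rho)+(\mu+1)^2P(\rho+1).$$
These numbers, and all constants implicit in $O(\cdot)$, depend only on $a,b,n$.

Blocks have rank at most $a$, so it suffices to show that $w_1(M)\le\alpha\,r(M)^2$ throughout $\mathcal C$ for some constant $\alpha$. Let $\alpha$ be large, and suppose that $M\in\mathcal C$ is a counterexample of least rank $r$. Since $w_1(M)\le d^{2a}P(r)$, we can force $r$ to be as large as we wish by our choice of $\alpha$. We will construct an $s$-configuration.

### Step 1. An expanding graph of ties

Let $V_0$ be the set of generic points $g_F$ of $M^+$. Let $G_0$ be the simple graph on $V_0$ whose edges are the tied pairs.

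Fix $e=g_F$. The matroid $(M^+/e)|E(M)$ is in $\mathcal C$ and has rank $r-1$. By the minimality of $r$ and Lemma 3.3, the element $e$ affects at least $\alpha r/d^{2a}$ blocks of $M$.

A block $F'\ne F$ does not span $e$. So if it is affected, then $F'\subseteq\operatorname{cl}(L+e)$ for a block $L\ne F'$. Then $g_{F'}\in\operatorname{cl}(L+e)\setminus\operatorname{cl}(L)$, so $g_{F'}$ is tied to $e$. For large $\alpha$, it follows that $G_0$ has minimum degree at least $2(D+1)r$. Also $|V_0|\le P(r)$.

Put $\beta=r/\log_2|V_0|$, so that $\beta=\Omega(r/\log r)$. Call $(N,G)$ *admissible* if

- $N$ is a contraction of $M^+$, and $G$ is a subgraph of $G_0$ with $v\ge2$ vertices,
- the neighbourhood $\Gamma(e)$ in $G$ of each vertex $e$ is scattered in $N$, and
- $|E(G)|\ge v\,\big(D\,r(N)+\beta\log_2v\big)$.

The pair $(M^+,G_0)$ is admissible by Lemma 5.2. Choose an admissible pair $(N,G)$ with $r(N)$ minimum and, subject to that, with $v$ minimum. Until Step 4, ranks and closures are taken in $N$.

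Write $\|S\|$ for the number of edges inside $S\subseteq V(G)$. By minimality, every nonempty proper subset $S$ satisfies
$$\|S\|\le|S|\big(D\,r(N)+\beta\log_2|S|\big)\le(D+1)r|S|.\tag{8}$$
Applying the first inequality to $S$ and its complement shows that
$$\text{if }|S|\le v/2,\text{ then at least $\beta|S|$ edges leave }S.\tag{9}$$
In particular, $G$ has minimum degree at least $\beta$.

**Claim 7.1.** *If $U$ is a flat with $P(r(U))\le\beta/2$, then every vertex has a neighbour outside $U$, and $G-U$ is connected with diameter $O(\log^2r)$.*

*Proof.* By (4), each vertex has at most $\beta/2$ neighbours in $U$. This gives the first assertion.

Let $S_i$ be the ball of radius $i$ about a vertex of $G-U$. While $|S_i|\le v/2$, (8) and (9) give
$$\|S_{i+1}\|\ge\|S_i\|+\frac\beta2|S_i|\ge\Big(1+\frac1{2(D+1)\log_2|V_0|}\Big)\|S_i\|.$$
We have $\|S_1\|\ge1$ and $\|S_i\|\le|V_0|^2$. So $|S_i|>v/2$ for some $i=O(\log^2r)$. Any two such balls intersect. ∎

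### Step 2. Short circuits in neighbourhoods

Let $e\in V(G)$ and $Z\subseteq E(N)$. A *$Z$-witness for $e$* is a pair $(A,A')$ of $(\mu+1)$-subsets of $\Gamma(e)$ such that
$$\operatorname{cl}(A)\cap\operatorname{cl}(A')\not\subseteq\operatorname{cl}(Z),\qquad A'\cap\operatorname{cl}(Z+x)=\varnothing\ \text{ for all }x\in A.$$
A $Z$-witness is also a $Z'$-witness for every $Z'\subseteq Z$.

In $N/Z$, the sets $A$ and $A'$ are disjoint and not skew, so some circuit in $A\cup A'$ meets both. By the second condition, this circuit has at least three elements.

Call $e$ *rich* if it has a $Z$-witness for every $Z$ of rank at most $\rho$.

**Claim 7.2.** *The set of rich vertices has rank at least $k$.*

*Proof.* Suppose not. By (4), every vertex has at most $P(k)$ rich neighbours. So at most $P(k)v$ edges meet rich vertices; mark these edges.

For each non-rich vertex $e$, fix a set $Z_e$ of rank at most $\rho$ for which $e$ has no witness. Let $\Delta$ be the maximum degree of $G$, so $\Delta\ge\beta\ge2\mu$. A neighbourhood of size $\Delta$ contains at least $\Delta/2$ nonloops. Choose one of these, $f$, uniformly at random. For each non-rich $e$, we mark further edges as follows.

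If $f\in\operatorname{cl}(Z_e)$, mark all edges at $e$. By (4), this happens with probability at most $2P(\rho)/\Delta$. So it accounts for at most $2P(\rho)$ edges in expectation.

Otherwise, take a maximal family $\mathcal A$ of disjoint $(\mu+1)$-subsets of $\Gamma(e)$ that have rank at most $a$ in $N/f$. Mark the edges from $e$ to their union. Since $\Gamma(e)$ is scattered in $N$, each member of $\mathcal A$ spans $f$. If $A\in\mathcal A$, then, as there is no $Z_e$-witness, every member of $\mathcal A$ meets $\bigcup_{x\in A}\operatorname{cl}(Z_e+x)$. By (4), $|\mathcal A|\le(\mu+1)P(\rho+1)$. So we mark at most $(\mu+1)^2P(\rho+1)$ edges for $e$.

For some $f$, at most $Dv$ edges are marked in total. Deleting them leaves a graph $G'$ in which every neighbourhood is scattered in $N/f$. Then $(N/f,G')$ is admissible, contradicting the minimality of $r(N)$. ∎

Fix an independent set $W$ of $k$ rich vertices.

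### Step 3. Skew triangles

**Claim 7.3.** *There is a set $K\supseteq W$ of rank at most $\rho$ such that $N/K$ has an $s$-system, coloured by $W$, whose triangles of colour $e$ lie in $\Gamma(e)$.*

*Proof.* For $e\in W$ and $r(Z)\le\rho$, let $\phi_e(Z)$ be the maximum of $r(A\cup A'\mid Z)$ over the $Z$-witnesses $(A,A')$ for $e$. This is an integer between $0$ and $\nu$, and it does not increase when $Z$ grows.

Start with $Z=W$. Whenever some superset of $Z$ of rank at most $r(Z)+\theta$ has a smaller value of $\sum_{e\in W}\phi_e$, replace $Z$ by that superset. There are at most $k\nu$ replacements. We end with a set $Z$ of rank at most $\rho-\theta$ such that
$$\phi_e(Z')=\phi_e(Z)\quad\text{whenever }e\in W,\ Z\subseteq Z',\ r(Z')\le r(Z)+\theta.$$

Now choose sets $S_1,\dots,S_{ks}$ successively, $s$ of them for each $e\in W$. Put $Z_j=Z\cup S_1\cup\dots\cup S_{j-1}$, and let $S_j=A\cup A'$ for a $Z_j$-witness attaining $\phi_e(Z_j)$. This is also a $Z$-witness, so
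$$r(S_j\mid Z)\le\phi_e(Z)=\phi_e(Z_j)=r(S_j\mid Z_j).$$
Thus the $S_j$ are mutually skew in $N/Z$. Each contains a circuit of $N/Z$ with at least three elements. Obtain $K$ by adding to $Z$ all but three elements of each of these circuits. ∎

Let $S$ be the union of these triangles. It has rank $2ks$ in $N/K$.

### Step 4. Roundness

**Claim 7.4.** *Let $Q$ be a contraction of $N$, and let $U=\operatorname{cl}_Q(S)$. Suppose that $P(r_N(U))\le\beta/2$ and that $U$ is not round in $Q$. Then there are an independent set $I$ of $Q/U$ with $|I|=O(\log^2r)$, and an element $z\in\operatorname{cl}_{Q/I}(S)$, such that no round subset of $U$ spans $z$ in $Q/I$.*

*Proof.* The set $U$ is a flat of $N$. By Claim 7.1, we can choose a neighbour outside $U$ for each vertex of $S$, and join these neighbours by short paths in $G-U$. This gives a subgraph $H$ of $G$ with $O(\log^2r)$ edges such that $H-S$ is connected and avoids $U$, and every vertex of $S$ has a neighbour in $H-S$.

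For the rest of this proof we work in $Q$. For each edge $xy$ of $H$, choose a solid set $L_{xy}$ tying $x$ to $y$. Let $E'$ be the union of $U$, $V(H)$ and these sets. Then $r(E'\mid U)=O(\log^2r)$.

Partition $U$ into sets $A_1,A_2$, neither of which spans $U$. We claim that every partition $(X_1,X_2)$ of $E'$ with $A_i\subseteq X_i$ satisfies
$$\sqcap(X_1,X_2)>\sqcap(A_1,A_2).\tag{10}$$

If not, then equality holds by monotonicity, and so
$$r(X_1\mid A_1)+r(X_2\mid A_2)=r(E'\mid U)\le r(X_1\mid U)+r(X_2\mid U).$$
Since $r(X_i\mid U)\le r(X_i\mid A_i)$, all these inequalities are equalities. Put $F_i=\operatorname{cl}(X_i)$. The sets $X_1,X_2$ are skew in $Q/U$, so $F_1\cap F_2\subseteq U$. Moreover $r(U\mid X_i)=r(U\mid A_i)>0$, so neither $F_i$ contains $U$.

Let $xy$ be an edge of $H$ with $x\in F_1\setminus U$; then $x\notin F_2$. The solid set $L_{xy}$ lies in $F_1$ or $F_2$. If it lies in $F_1$, then $y\in\operatorname{cl}(L_{xy}+x)\subseteq F_1$. If it lies in $F_2$, then $y\notin F_2$ because $x\in\operatorname{cl}(L_{xy}+y)$, so again $y\in F_1$.

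By symmetry, we may assume that $F_1$ contains a vertex of $H-S$. It then contains all of $V(H)$, hence $S$, and hence $U$. This contradiction proves (10).

By (E), applied to $Q|E'$, some $C\subseteq E'\setminus U$ satisfies $\sqcap_{Q/C}(A_1,A_2)>\sqcap_Q(A_1,A_2)$. Let $I$ be a basis of $C$ in $Q/U$, and put $Q'=Q/I$. Then $Q'|U=Q|U$ and $C\subseteq\operatorname{cl}_{Q'}(U)$.

Contracting an element spanned by $A_1$ or by $A_2$ cannot increase $\sqcap(A_1,A_2)$. So some $z\in C$ lies in neither $\operatorname{cl}_{Q'}(A_1)$ nor $\operatorname{cl}_{Q'}(A_2)$. Every round subset of $U$ lies in one of these two flats, so none spans $z$. ∎

Start with $Q=N/K$. While $\operatorname{cl}_Q(S)$ is not round, apply Claim 7.4 and replace $Q$ by $Q/I$. During the first $2^{2ks}$ applications we have $r_N(\operatorname{cl}_Q(S))=O(\log^2r)$. Since $P$ is a polynomial and $\beta=\Omega(r/\log r)$, the hypothesis of the claim holds when $r$ is large.

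Each application preserves the restriction to the previous closure of $S$. So the elements $z$ form a $2$-fresh sequence of rank at most $2ks$. By Lemma 3.2, the process stops after fewer than $2^{2ks}$ applications, and then $\operatorname{cl}_Q(S)$ is round.

Now contract a basis of $Q/S$. We obtain a set $K^*\supseteq W$ such that $N/K^*$ is round and still has the $s$-system of Claim 7.3. Let $J$ be a basis of $K^*$ in $N/W$. Then $W$ is independent in $N/J$, and $(N/J)/W=N/K^*$. Adjacent vertices of $G$ are tied in $N/J$. Thus $(N/J,W)$ is an $s$-configuration, contrary to Proposition 6.4. This proves Theorem 3. ∎

## 8. Proof of Theorem 1

Suppose that outcomes 3 and 4 fail. Then $\mathcal M$ omits $U_{a+1,b}$ for some $b>a$, and by (D), $\tau_a$ is polynomially bounded on $\mathcal M$. For $n\ge a$,
$$\tau_a(\mathrm{PG}(n-1,q))\ge\frac{q^n-1}{q^a-1}\ge2^{n-a}.$$
So there is an $n$ such that $\mathcal M$ contains no $\mathrm{PG}(n-1,q)$. By Theorem 3, $\tau_a(M)=O(r(M)^2)$ on $\mathcal M$.

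If $\mathcal M$ contains all graphic matroids or all bicircular matroids, then outcome 2 holds. Otherwise it omits one of each. Every graphic matroid is a minor of some $M(K_m)$, and every bicircular matroid is a minor of some $B(K_m)$, as one sees by subdividing edges to make the graph simple. Hence $\mathcal M$ omits both $M(K_m)$ and $B(K_m)$ for some $m$, and Theorem 2 gives outcome 1. ∎
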